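\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{defin}[theo]{Definition}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\al}{\alpha}
\newcommand{\ep}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Cost of controlling no-slip flows]{On the cost of global controllability of the Navier--Stokes equations with no-slip boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

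\begin{abstract}
We estimate the size of a localized force which steers a viscous incompressible fluid in a smooth bounded domain of dimension two or three, under the no-slip condition. We prove that the cost of global approximate controllability of the Navier--Stokes equations is at most polynomial in the inverses of the viscosity and of the control time. For the Stokes equations it is exponential. The cost of bringing the fluid exactly to rest is at most quasi-polynomial in the size of the initial velocity.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Om\subset\mathbb R^n$, $n=2,3$, be a bounded connected open set with $C^\infty$ boundary, and let $\om\subset\Om$ be nonempty and open. We consider the Navier--Stokes equations
\begin{equation}\label{NS}
u_t-\nu\Delta u+(u\cdot\na)u+\na\pi=f,\qquad \dv u=0\quad\mbox{in }\Om\times(0,T),
\end{equation}
with the conditions
\begin{equation}\label{BC}
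u=0\quad\mbox{on }\pa\Om\times(0,T),\qquad u|_{t=0}=u_0 .
\end{equation}
A \emph{control} is a force $f$ which vanishes outside $\om$. We write $\|\cdot\|$ for the norm of $L^2(\Om)$, and $\cH$, $\cV$ for the closures in $L^2$, $H^1$ of the divergence-free fields in $C_c^\infty(\Om)$. Given $u_0,u_1\in\cH$ and $\ep>0$, we ask how large a control must be in order that
\begin{equation}\label{goal}
\|u(T)-u_1\|\le\ep .
\end{equation}

Let us first drop the convection term. The resulting Stokes equations can be driven to rest at a cost of order $e^{C/(\nu T)}$, see \cite{CSL}. An exponential cost cannot be avoided, even for the approximate goal \eqref{goal} with $\ep$ fixed. Indeed, if $u_1-u_0$ is not curl-free in $\Om\setminus\overline\om$, and $\ep$ and $\nu T$ are small, then every control which achieves \eqref{goal} for the Stokes equations satisfies
\begin{equation}\label{stokes}
\|f\|_{L^1(0,T;L^2)}\ge e^{c/(\nu T)}
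\end{equation}
(see Appendix \ref{appB}). The reason is that vorticity leaves $\om$ only by diffusion.

For \eqref{NS}--\eqref{BC}, J.-L.~Lions \cite{L91} asked whether \eqref{goal} can be achieved at all. He also raised the question of the cost, and suggested that unstable or turbulent systems should be cheaper to control; see \cite{L97}, and \cite{LZ97} for linear models. Local exact controllability is proved in \cite{FGIP}. Global results were obtained under Navier slip conditions in \cite{Co,CMS}, and under the no-slip condition in a rectangle, with an additional small distributed force, in \cite{CMSZ}.

The first question of Lions was very recently answered by Huang, Liu and Zhuo \cite{HLZ} and by Liao, L\"u, Wang and Zhang \cite{LLWZ}. They prove global approximate controllability and global exact controllability to trajectories in any positive time, and they also treat scalar controls. Both proofs obtain oscillating controls from the Hahn--Banach theorem, and then let the frequency tend to infinity with the help of boundary layer expansions. To our knowledge, no explicit bound for the cost in terms of $\nu$, $T$, $\ep$ or the data is known for large no-slip flows.

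We give such bounds here. The first theorem shows that convection lowers the cost \eqref{stokes} to a polynomial one.

\begin{theo}\label{thm1}
Let $u_0,u_1\in\cH$ and $0<\ep\le1$. There is $p$, depending only on $\Om,\om,u_0,u_1,\ep$, with the following property. For all $\nu,T\in(0,1]$ there are a control $f$ and a Leray--Hopf solution of \eqref{NS}--\eqref{BC} which satisfy \eqref{goal} and
\begin{equation}\label{cost1}
\|f\|_{L^\infty(\Om\times(0,T))}\le\Big(\frac2{\nu T}\Big)^p .
\end{equation}
If $u_0,u_1\in\cV$ and $\|\na u_0\|,\|\na u_1\|\le R$ with $R\ge1$, one can achieve
\begin{equation}\label{cost2}
\|f\|_{L^\infty(\Om\times(0,T))}\le\Big(\frac{2R}{\ep\nu T}\Big)^{p},\qquad p=\Big(\frac{2R}{\ep}\Big)^m,
\end{equation}
where $m$ depends only on $\Om,\om$. If moreover $u_0,u_1$ are supported in a compact set $K\subset\Om$, then $p$ in \eqref{cost2} can be taken to depend only on $\Om,\om,K$.
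\end{theo}

\begin{theo}\label{thm2}
There is $m$, depending only on $\Om,\om$, such that for all $u_0\in\cH$ and $\nu,T\in(0,1]$ there are a control $f$ and a Leray--Hopf solution of \eqref{NS}--\eqref{BC} with $u(T)=0$ and
\[
\|f\|_{L^2(\Om\times(0,T))}\le\exp\Big[\Big(\frac1{\nu T}+\log(2+\|u_0\|)\Big)^m\Big].
\]
\end{theo}

Some power of $1/T$ is necessary in \eqref{cost1}: if $\|u_1\|>\|u_0\|+\ep$, the energy inequality gives $\|f\|_{L^\infty}\ge c/T$. Our exponents are not optimal. In particular, we do not decide whether the cost of \eqref{goal} stays bounded as $\nu\to0$, nor whether the bound of Theorem \ref{thm2} can be made polynomial in $\|u_0\|$. In dimension three the control is constructed together with the solution, and uniqueness is not claimed.

We now describe the proof. A short impulsive force adds $P\ph$ to the velocity, where $\ph$ is supported in $\om$ and $P$ is the Helmholtz projection. We call this operation a \emph{kick}. The main step shows that if kicks supported in a ball have polynomial cost, then so do kicks supported in a slightly larger ball. The exponent is multiplied by a fixed constant, so a chain of balls reaches distance $\delta$ from the wall with an exponent $\delta^{-m}$.

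To enlarge the ball we use the multipoles $(z_1+iz_2)^k|z|^{2-n-2k}$. Their gradients can be switched on and off at will by forces in the ball, since the pressure transmits them instantaneously. For large $k$ they are exponentially small near the wall, so that no boundary layer has to be constructed. Their commutators are differential rotations. We find an explicit combination which turns a point just outside the ball into the ball. It has three properties in terms of a large parameter $M$: its coefficients are at most $M$, its Lipschitz constant is $O(\sqrt{\log M})$, and its size near the wall is at most $M^{-q}$, where $q$ is as large as we wish. We turn, kick, and turn back.

Several ingredients come from earlier work. Moving the fluid into the control region by potential flows is the return method of Coron \cite{Co} and Glass \cite{Gl}. Transporting the velocity as a one-form into $\om$ and back is used in \cite{HLZ,LLWZ}. Brackets of harmonic gradients with small wall traces, and Kelvin transforms, are used in \cite{HLZ}. Generating new controls from large short impulses is in the spirit of Agrachev and Sarychev \cite{AS}. What is new is the explicit construction of Section \ref{sec3} and the quantitative induction on the control region. We use no result of \cite{HLZ,LLWZ}.

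Section \ref{sec2} contains the notation and the basic estimates. The multipoles are studied in Section \ref{sec3}, and the control region is enlarged in Section \ref{sec4}. Both theorems are proved in Section \ref{sec5}.

\section{Preliminaries}\label{sec2}

Until Section \ref{sec5} we take $\nu=1$, and $C$ denotes constants which depend only on $\Om$. The parameter $M$ is always at least $2$, so multiplicative constants can be absorbed in $M^C$.

We put $d(x)=\operatorname{dist}(x,\pa\Om)$ and $|a|_k=\max_{l\le k}\sup_\Om|\na^la|$. We write $(\na a)_{ij}=\pa_ja_i$, and $\|\na a\|_\infty$ for the supremum of the operator norm of this matrix. Further,
\[
W(a)=\na a-(\na a)^T,\qquad [a,b]=(a\cdot\na)b-(b\cdot\na)a,\qquad(\dv\Psi)_i=\sum_j\pa_j\Psi_{ij}.
\]
If $\Psi$ is skew-symmetric, then $\dv\Psi$ is divergence-free. We have $(a\cdot\na)a=W(a)a+\frac12\na|a|^2$, and $\Delta a=\dv W(a)$ when $\dv a=0$.

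Let $\Phi$ be a volume-preserving diffeomorphism which is the identity outside a compact subset of $\Om$. It acts on fields, regarded as one-forms, by
\[
\Phi_*\al=(\na\Phi^{-1})^T(\al\circ\Phi^{-1}).
\]
This action maps gradients to gradients. Hence
\begin{equation}\label{push}
P\Phi_*\al=P\Phi_*P\al,\qquad\|\Phi_*\al\|\le\|\na\Phi^{-1}\|_\infty\|\al\|.
\end{equation}
If $\Phi^s$ is the flow of a divergence-free $X\in C_c^\infty(\Om)$, then $\al_s=\Phi^s_*\al$ solves
\begin{equation}\label{transport}
\pa_s\al_s+W(\al_s)X=-\na(X\cdot\al_s).
\end{equation}

A Leray--Hopf solution is a weak solution in $C_w([0,T];\cH)\cap L^2(0,T;\cV)$ which satisfies the energy inequality between $s$ and every $t\ge s$, for $s=0$ and for almost every $s$. Such solutions exist for $u_0\in\cH$ and $f\in L^2$ (see \cite{So}), and they can be concatenated. We call a solution \emph{free} if $f=0$.

For a smooth divergence-free field $U$ which vanishes on $\pa\Om$, put
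\[
\cN(U)=P\big(U_t+(U\cdot\na)U-\Delta U\big).
\]
The usual weak--strong argument gives, for every Leray--Hopf solution and $w=u-U$,
\[
\tfrac12\|w(t)\|^2\le\tfrac12\|w(0)\|^2+\int_0^t\big(\|\na U\|_\infty\|w\|^2+\|\cN(U)-Pf\|\,\|w\|\big).
\]
Therefore
\begin{equation}\label{rel}
\|w(t)\|\le\Big(\|w(0)\|+\int_0^t\|\cN(U)-Pf\|\Big)\exp\int_0^t\|\na U\|_\infty .
\end{equation}

The next lemma is a form of Kato's boundary corrector \cite{Ka}. Its proof is recalled in Appendix \ref{appA}.

\begin{lemm}\label{cut}
For $0<h\le1$ there is a linear map $J_h$ from smooth fields on $\overline\Om$ to divergence-free fields in $C_c^\infty(\Om)$ such that $J_h\al=P\al$ on $\{d\ge h\}$ and
\[
\|J_h\al-P\al\|\le Ch^{1/2}|\al|_2,\qquad |J_h\al|_k\le Ch^{-k-1}|\al|_{k+2}\quad(k\le6).
\]
\end{lemm}

\begin{lemm}\label{rest}
Let $u_0\in\cH$ and $\al\in C^\infty(\overline\Om)$ satisfy $\|u_0\|,|\al|_4\le M$. There is $\sigma=M^{-C}\le1/M$ such that every free solution from $u_0$ has the following properties.
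\begin{itemize}
\item[(i)] $\|u(t)-P\al\|\le\|u_0-P\al\|+1/M$ for $0\le t\le\sigma$.
\item[(ii)] There are $t\le\sigma$ and a smooth $\beta\in\cV$ with
\[
\|u(t)-\beta\|\le\frac1M,\qquad\|\beta-P\al\|\le\|u_0-P\al\|+\frac2M,\qquad|\beta|_8\le M^C.
\]
\end{itemize}
\end{lemm}

\begin{proof}
Choose $h=M^{-C}$ so that $U=J_h\al$ satisfies $\|U-P\al\|\le1/(4M)$. Then $|U|_2\le M^C$, and \eqref{rel} gives
\[
\|u(t)-P\al\|\le\Big(\|u_0-P\al\|+\frac1{4M}+tM^C\Big)e^{tM^C}+\frac1{4M}.
\]
Since $\|u_0-P\al\|\le CM$, this proves (i).

By the energy inequality there is $t\le\sigma$ with $u(t)\in\cV$ and $\|\na u(t)\|^2\le M^2/\sigma$. Let $\beta$ be the projection of $u(t)$ on the Stokes eigenfunctions with eigenvalue at most $\lambda=M^4/\sigma$. Then $\|u(t)-\beta\|\le1/M$. Elliptic regularity gives $|\beta|_8\le C\|\beta\|_{H^{10}}\le C\lambda^5M$.
\end{proof}

We say that a state $u\in\cH$ \emph{can be steered to $u'$ in time $\tau$ at cost $L$} if a Leray--Hopf solution joins $u$ to $u'$ in a time at most $\tau$, with a control bounded by $L$ in $L^\infty$. Under concatenation the times add, and the cost is the largest of the costs.

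\begin{defin}\label{acc}
Let $G=B(c,r)$ with $B(c,2r)\subset\Om$, and let $p\ge1$. The ball $G$ is \emph{$p$-accessible} if the following holds for every $M\ge2+1/r$. Whenever $u\in\cH$, $\al\in C^\infty(\overline\Om)$ and $\ph\in C_c^\infty(G)$ satisfy $\|u\|,|\al|_4,|\ph|_4\le M$, the state $u$ can be steered in time $1/M$ at cost $M^p$ to some $u'$ with
\begin{equation}\label{kick}
\|u'-P(\al+\ph)\|\le\|u-P\al\|+\frac1M .
\end{equation}
\end{defin}

We refer to \eqref{kick} as the kick $\ph$ with reference $\al$ and parameter $M$. The fields $\al$ and $\ph$ need not be divergence-free. Every ball contained in a $p$-accessible ball is $p$-accessible.

\begin{lemm}\label{base}
If $B(c,r)\subset\om$ and $B(c,2r)\subset\Om$, then $B(c,r)$ is $C$-accessible.
\end{lemm}

\begin{proof}
Use the control $f=\ph/\tau$ on $(0,\tau)$, and apply \eqref{rel} to $U=J_h(\al+t\ph/\tau)$. We have
\[
\int_0^\tau\|\cN(U)-Pf\|\le Ch^{1/2}M+C\tau|U|_2(1+|U|_2),\qquad|U|_2\le Ch^{-3}M,
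\]
where $|U|_2$ stands for the maximum in time. It suffices to choose first $h=M^{-C}$ and then $\tau=M^{-C}$.
\end{proof}

Finally, we quote the cost of null controllability for the Stokes equations. It is needed only for Theorem \ref{thm2}.

\begin{prop}[\cite{CSL}]\label{csl}
There is $C'$, depending on $\Om,\om$, such that for $0<\tau\le1$ and $z_0\in\cH$ some control $f$ with $\|f\|_{L^2(\Om\times(0,\tau))}\le e^{C'/\tau}\|z_0\|$ drives the solution of the no-slip Stokes equations from $z_0$ to $0$ at time $\tau$.
\end{prop}

\section{A rotation generated by harmonic multipoles}\label{sec3}

In this section $G=B(c,r)$ is a ball with $B(c,2r)\subset\Om$. We introduce a class of fields which are almost gradients outside $G$.

\begin{defin}
A divergence-free field $X\in C_c^\infty(B(c,7r/4))$ belongs to $\cX_G(L,\eta)$ if $X=X^0+\na\theta+E$, where $\theta$ and $E$ are smooth, $X^0\in C_c^\infty(G)$, and
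\[
|X|_9+|X^0|_9\le L,\qquad|E|_2\le\eta .
\]
\end{defin}

\begin{prop}\label{twist}
For every $q\ge1$ there are $\kappa\in(0,\frac14)$ and $M_0\ge2$, depending only on $q$ and $\Om$, with the following property. Let $M\ge M_0(2+1/r)^{20}$ and $r/2\le|x_0-c|\le(1+\kappa)r$. Then there is a field
\begin{equation}\label{V}
V=Z+\sum_{k=1}^I[X_k,Y_k],\qquad I\le\log M,\quad Z,X_k,Y_k\in\cX_G(M,M^{-q}),
\end{equation}
such that $\|\na V\|_\infty\le\frac1{10}\log M$, and the time-one flow of $V$ maps $x_0$ into $B(c,3r/4)$.
\end{prop}

\begin{proof}
\emph{Step 1. The bracket of a multipole.} For $z\in\mathbb R^n\setminus\{0\}$ put
\[
\rho=|z|,\qquad z_1+iz_2=\sigma e^{i\vartheta},\qquad y=\sigma^2/\rho^4,\qquad K(z)=(-z_2,z_1,0),
\]
where the last component of $K$ is omitted if $n=2$. For $k\ge2$ the function
\[
f_k=(z_1+iz_2)^k\rho^{2-n-2k}
\]
is the Kelvin transform of a harmonic polynomial, and so it is harmonic. We claim that
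\begin{equation}\label{bracket}
[\na\re f_k,\na\im f_k]=2k^2(k-1)\rho^{-4-2n}\big(y^{k-2}+w_k\rho^2y^{k-1}\big)K,
\end{equation}
where
\[
w_k=\frac{n(2k+n-2)}{2k(k-1)}=\frac n{k-1}+\frac{n(n-2)}2\Big(\frac1{k-1}-\frac1k\Big).
\]

Write $f=f_k=ae^{ik\vartheta}$, with $a=\sigma^k\rho^{-l}$ and $l=2k+n-2$. The bracket equals $B=\im(\na^2f\,\na\bar f)$. It is invariant under rotations in $\vartheta$. The reflection $z_2\mapsto-z_2$ exchanges $f$ and $\bar f$, and hence it transforms $B$ into $-B$. Consequently $B$ is parallel to $K$.

Differentiating $K\cdot\na f=ikf$, we get $\na^2f\,K=ik\na f-(\pa_2f,-\pa_1f,0)$. Therefore
\[
B\cdot K=k|\na f|^2-2\im(\pa_1\bar f\,\pa_2f)
=k\Big(|\na a|^2+\frac{k^2a^2}{\sigma^2}-\frac{2a\,\pa_\sigma a}{\sigma}\Big).
\]
Here
\[
\frac{|\na a|^2}{a^2}=\frac{k^2}{\sigma^2}+\frac{l^2-2kl}{\rho^2},\qquad
\frac{\pa_\sigma a}{\sigma a}=\frac k{\sigma^2}-\frac l{\rho^2}.
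\]
It follows that
\[
B\cdot K=ka^2\Big(\frac{2k(k-1)}{\sigma^2}+\frac{nl}{\rho^2}\Big).
\]
Since $|K|=\sigma$ and $a^2=y^k\rho^{4-2n}$, this is \eqref{bracket}.

\emph{Step 2. A combination with a small Lipschitz constant.} Let $j,N\ge1$ be integers, to be chosen in Step 4. We write $C_j$ for constants which depend only on $j$ and $\Om$. Put
\[
g(y)=(j+1)\Big(1+\frac1j\Big)^jy^j(1-y),\qquad D=2e(j+1).
\]
On $[0,1]$ we have $0\le g\le1$. The value $1$ is attained only at $y_*=j/(j+1)$, and $g''(y_*)<0$. Thus $|g'|^2\le C_j(1-g)$, which gives
\begin{equation}\label{gN}
|(g^N)'|\le C_jNg^{N-1}\sqrt{1-g}\le C_j\sqrt N\quad\mbox{on }[0,1].
\end{equation}
Expand
\[
g(y)^N=\sum_{k=jN+2}^{(j+1)N+2}b_ky^{k-2},\qquad\sum_k|b_k|\le D^N .
\]
By \eqref{bracket},
\begin{equation}\label{mu}
\sum_k\frac{b_k}{2k^2(k-1)}[\na\re f_k,\na\im f_k]=\mu K,\qquad
\mu=\frac{g(y)^N+\rho^2g_1(y)}{\rho^{4+2n}},
\end{equation}
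where
\[
g_1(y)=\sum_kb_kw_ky^{k-1}=\int_0^y\Big(n+\frac{n(n-2)}2\Big(1-\frac ty\Big)\Big)g(t)^N\,dt .
\]
The integral formula shows that $0\le g_1\le C$ and $|g_1'|\le C$ on $[0,1]$.

For $\rho\ge1$ we have $0\le y\le1$. So \eqref{gN} yields
\begin{equation}\label{mulip}
|\mu|+|\na\mu|\le C_j\sqrt N\quad\mbox{for }1\le\rho\le3 .
\end{equation}
Let $\rho_*=(1+1/j)^{1/2}$ and $z_*=\rho_*e_1$. At this point $y=y_*$, and therefore $\mu(z_*)\ge\rho_*^{-4-2n}\ge1/C$.

\emph{Step 3. Cutting off.} Put $\rho_1=(1+\rho_*)/2$. Let $\chi(\rho)$ be smooth, supported in $(1,3)$, and equal to $1$ on $[\rho_1,2]$. We call $\{1\le\rho\le\rho_1\}$ the inner shell and $\{2\le\rho\le3\}$ the outer shell.

The field $\na f_k$ is divergence-free and homogeneous of degree $1-n-k$, so that $\dv(\na f_k\otimes z-z\otimes\na f_k)=-k\na f_k$. Hence
\[
T_k=-\frac1k\dv\big(\chi(\na f_k\otimes z-z\otimes\na f_k)\big)
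\]
is divergence-free, and $T_k-\na(\chi f_k)$ is supported in the two shells. Define
\[
X_k=\frac{\pi}{\mu(z_*)}\,\frac{b_k}{2k^2(k-1)}\re T_k,\qquad Y_k=\im T_k,\qquad V=\frac{\pi}{\mu(z_*)}\chi\mu K .
\]
The field $V$ is divergence-free, because $\chi\mu$ does not depend on $\vartheta$. Its time-one flow maps $z_*$ to $-z_*$, and $\|\na V\|_\infty\le C_j\sqrt N$ by \eqref{mulip}. By \eqref{mu}, the divergence-free field $Z=V-\sum_k[X_k,Y_k]$ is supported in the two shells.

Thus each of $X_k,Y_k,Z$ is the sum of a gradient, a field $X^0$ supported in the inner shell, and a field $E$ supported in the outer shell. For $\rho\ge1$ and $i\le12$ we have $|\na^if_k|\le Ck^i\rho^{-k}$, and all our indices satisfy $k\ge jN$. Therefore
\begin{equation}\label{sizes}
|X|_9+|X^0|_9\le C_jN^CD^N,\qquad|E|_2\le C_jN^CD^N2^{-jN}
\end{equation}
for each of these fields $X$.

\emph{Step 4. Position and parameters.} Fix $j$ so large that $j\log2\ge4(q+2)\log D$. This is possible because $D$ grows only linearly in $j$. Put
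\[
\kappa=\frac{\rho_*-\rho_1}8,\qquad N=\Big\lfloor\frac{\log M}{4\log D}\Big\rfloor .
\]
Rotate the axes so that $x_0-c$ is a positive multiple of $e_1$. Set
\[
x=c'+\frac r4z,\qquad c'=x_0-\frac r4z_* ,
\]
and transfer each field $X(z)$ to $\frac r4X(4(x-c')/r)$. This preserves brackets, Lipschitz constants and flows. It multiplies the norms in \eqref{sizes} by at most $C(2+1/r)^8\le CM^{2/5}$.

We have $|c'-c|=|x_0-c|-\rho_*r/4$. So the inner shell lies in $\overline{B(c,(1-\kappa)r)}\subset G$, and $\{\rho\le3\}$ lies in $B(c,7r/4)$. The image $-z_*$ of $z_*$ is at distance
\[
\Big||x_0-c|-\frac{\rho_*r}2\Big|\le\Big(\frac12+\kappa\Big)r<\frac{3r}4
\]
from $c$.

Finally, $D^N\le M^{1/4}$ and $2^{-jN}\le2^jM^{-q-2}$. Hence, if $M_0$ is large, all the fields belong to $\cX_G(M,M^{-q})$. Also the number $N+1$ of brackets is at most $\log M$, and $C_j\sqrt N\le\frac1{10}\log M$.
\end{proof}

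\section{Extension of the control region}\label{sec4}

Throughout this section $G=B(c,r)$ is $p$-accessible, and $M\ge2+1/r$ unless otherwise stated. No constant $C$ depends on $p$ or on $G$.

\subsection{Flows of almost potential fields}
We first replace a force in $G$ by a sequence of kicks.

\begin{lemm}\label{track}
Let $0<\tau\le1$. Let $U,F$ be smooth fields on $[0,\tau]\times\overline\Om$, where $U$ is divergence-free and vanishes on $\pa\Om$, and $F$ is supported in a compact subset of $[0,\tau]\times G$. Assume that $|U(t)|_4,|F(t)|_6\le M$ for all $t$, and
\[
\int_0^\tau\|\na U\|_\infty\le2,\qquad\int_0^\tau\|\cN(U)-PF\|\le\zeta\le1 .
\]
Then every $u\in\cH$ with $\|u\|\le M$ can be steered in time $\tau+1/M$ at cost $M^{Cp}$ to some $u'$ with
\[
\|u'-U(\tau)\|\le C\big(\|u-U(0)\|+\zeta+1/M\big).
\]
\end{lemm}

\begin{proof}
Choose $h=M^{-C}$ so that $\|J_hF-PF\|\le1/M$ for all $t$. Divide $[0,\tau]$ into $L$ intervals $[t_i,t_{i+1}]$ of length $\ell=\tau/L$. On each of them put
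\[
\ph_i(t)=\int_{t_i}^tF,\qquad U_i=U-J_h\ph_i .
\]
Then $|J_h\ph_i|_4\le\ell M^C$, and
\[
\big\|\cN(U_i)-(\cN(U)-PF)-(PF-J_hF)\big\|\le\ell M^C .
\]
We fix $L\le M^C$ so large that both right-hand sides are at most $1/M$.

Suppose that the current state is at distance $e_i$ from $U(t_i)=U_i(t_i)$. Let it evolve freely for the time $\ell$, and compare it with $U_i$ by \eqref{rel}. Then apply the kick $\ph_i(t_{i+1})$ with reference $U_i(t_{i+1})$ and a parameter $M'=M^C\ge LM$. Since $\|(P-J_h)\ph_i\|\le\ell/M$, the new distance to $U(t_{i+1})$ satisfies
\[
e_{i+1}\le\Big(e_i+\int_{t_i}^{t_{i+1}}\|\cN(U)-PF\|+\frac{2\ell}M\Big)\exp\Big(\ell+\int_{t_i}^{t_{i+1}}\|\na U\|_\infty\Big)+\frac\ell M+\frac1{M'} .
\]
Hence $e_i\le C(e_0+\zeta+1/M)$ for all $i$. In particular all states have norm at most $CM$, so the kicks are allowed. Their total duration is at most $L/M'\le1/M$.
\end{proof}

\begin{lemm}\label{flow}
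There is $q_1$, depending only on $\Om$, such that the following holds. Let $X\in\cX_G(1,M^{-q_1})$, and let $\Phi$ be its time-one flow. Let $u\in\cH$ and $\al\in C^\infty(\overline\Om)$ satisfy $\|u\|,|\al|_8\le M$. Then $u$ can be steered in time $1/M$ at cost $M^{Cp}$ to some $u'$ with
\[
\|u'-P\Phi_*\al\|\le C\big(\|u-P\al\|+1/M\big).
\]
\end{lemm}

\begin{proof}
Let $\al_s=\Phi^s_*\al$, so that $|\al_s|_8+|\pa_s\al_s|_2\le CM$ for $0\le s\le1$. Fix a smooth nondecreasing $\gamma_0:[0,1]\to[0,1]$ which is $0$ near $0$ and $1$ near $1$. Put
\[
\gamma(t)=\gamma_0(t/\tau),\qquad v=J_h\al_{\gamma(t)},\qquad U=\gamma'X+v .
\]
We take $h<r/4$. Then $v=P\al_\gamma$ near $\supp X$, and so $W(v)=W(\al_\gamma)$ there. By \eqref{transport},
\[
P\big(v_t+\gamma'W(v)X\big)=\gamma'(J_h-P)\pa_s\al_s\big|_{s=\gamma}.
\]
Write $X=X^0+\na\theta+E$, and define
\[
F=\gamma''X^0-\gamma'\dv W(X^0)+\gamma'W(X^0)U .
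\]
This field is supported in $G$. Since $W(\na\theta)=0$ and $P\na\theta=0$, we obtain
\begin{align*}
\cN(U)-PF={}&\gamma'(J_h-P)\pa_s\al_s\big|_{s=\gamma}+P\big(W(v)v-\Delta v\big)\\
&+P\big(\gamma''E-\gamma'\dv W(E)+\gamma'W(E)U\big).
\end{align*}
With $|v|_2\le Ch^{-3}M$, this gives
\[
\int_0^\tau\|\cN(U)-PF\|\le Ch^{1/2}M+C\tau h^{-6}M^2+CM^{-q_1}\big(\tau^{-1}+h^{-3}M\big).
\]
We also have $\int_0^\tau\|\na U\|_\infty\le1+C\tau h^{-3}M$.

Choose successively $h=M^{-C}$, $\tau=M^{-C}\le1/(2M)$ and $q_1$, so that the first integral is at most $1/M$ and the second at most $2$. Then $|U|_6,|F|_6\le M^C$. Moreover $U(0)=J_h\al$ and $U(\tau)=J_h\Phi_*\al$ are within $C/M$ of $P\al$ and $P\Phi_*\al$. Lemma \ref{track}, with a parameter $M^C\ge2M$, completes the proof.
\end{proof}

\subsection{Commutators}
The field \eqref{V} is produced by a very large number of flows, so the constant of Lemma \ref{flow} cannot be paid for each of them. We therefore smooth the state before each cycle of commutators. In this way the accumulated error is multiplied only by the Lipschitz constant of the whole cycle.

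\begin{prop}\label{conj}
There is $q$, depending only on $\Om$, such that the following holds. Let $V$ be of the form \eqref{V}, with $\|\na V\|_\infty\le\log M$, and let $\Phi^t$ be its flow. Let $u\in\cH$, $\al\in C^\infty(\overline\Om)$ and $\ph\in C_c^\infty(\Om)$ satisfy
\[
\|u\|,|\al|_4,|\ph|_4\le M,\qquad\Phi^1(\supp\ph)\subset G .
\]
Then $u$ can be steered in time $1/M$ at cost $M^{Cp}$ to some $u'$ which satisfies \eqref{kick}.
\end{prop}

\begin{proof}
We have $|V|_8\le M^C$, and $\|\na\Phi^t\|_\infty\le M$ for $|t|\le1$. Gronwall's inequality, applied to the successive derivatives of the flow, gives
\begin{equation}\label{flowbd}
|\Phi^t_*a|_4\le M^C|a|_4\qquad(|t|\le1).
\end{equation}

\emph{Step 1.} Let $C_0$ be a constant depending only on $\Om$, which is fixed in Step 2. We claim that if $q$ is large enough, $|a|_4\le M^{C_0}$ and $\|w-Pa\|\le1$, then the state $w$ can be steered in time $M^{-8}$ at cost $M^{Cp}$ to some $w'$ with
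\begin{equation}\label{claim}
\|w'-P\Phi^{\pm1}_*a\|\le2M\big(\|w-Pa\|+M^{-8}\big).
\end{equation}
Since $-V$ is also of the form \eqref{V}, we consider only the sign $+$.

Let $s\le1/M$ be such that $s^{-2}$ is an integer. Let $\Theta$ be obtained by following successively the time-one flows of
\[
sX_1,\ sY_1,\ -sX_1,\ -sY_1,\ \dots,\ sX_I,\ sY_I,\ -sX_I,\ -sY_I,\ s^2Z .
\]
These $4I+1$ fields belong to $\cX_G(1,M^{-q})$. Put $a_t=\Phi^t_*a$. For $s\le M^{-C}$, Taylor's formula shows that $\Theta^{-1}$ and $\Phi^{-s^2}$ both equal $\mathrm{Id}-s^2V$ up to an error at most $s^3M^C$ in $C^1$. With \eqref{flowbd}, we infer
\begin{equation}\label{theta}
\|\na\Theta^{-1}\|_\infty\le1+s^2\log M+s^3M^{C_1},\qquad\|\Theta_*a_t-a_{t+s^2}\|\le s^3M^{C_1}
\end{equation}
for $0\le t\le1$. Here and below $C_1$ does not depend on $s$. We shall take $1/s$ between $M^C$ and $2M^C$, with $C$ large compared with $C_0$ and $C_1$.

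We describe one cycle. Suppose that the state is at distance $e\le4M$ from $Pa_t$. Lemma \ref{rest}(ii), with parameter $s^{-3}$, leads to a state within $s^3$ of a smooth $\beta\in\cV$ such that
\[
\|\beta-Pa_t\|\le e+2s^3,\qquad|\beta|_8\le s^{-C}.
\]
Next we apply Lemma \ref{flow} to the $4I+1$ fields in turn, with the successive push-forwards of $\beta$ as references. Each flow multiplies the $C^8$ norm of the reference by at most $C$, and $C^{4I+1}\le M^C$ because $I\le\log M$. So we may use a single parameter $M'=s^{-C}\ge s^{-3}$, provided that
\begin{equation}\label{qchoice}
M^{-q}\le(M')^{-q_1}.
\end{equation}
The resulting state is within $C^{4I+1}(4I+2)s^3\le s^3M^{C_1}$ of $P\Theta_*\beta$. By \eqref{push},
\[
P\Theta_*\beta-Pa_{t+s^2}=P\Theta_*(\beta-Pa_t)+P(\Theta_*a_t-a_{t+s^2}).
\]
Thus, by \eqref{push} and \eqref{theta}, the distance $e'$ of the new state to $Pa_{t+s^2}$ satisfies
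\[
e'\le\big(1+s^2\log M+s^3M^{C_1}\big)(e+2s^3)+2s^3M^{C_1}.
\]
The cycle takes a time at most $(4I+2)s^3$.

We now fix $s$, and perform $s^{-2}$ cycles, starting from $t=0$. The product of the factors in the recursion is at most $M\exp(sM^{C_1})\le2M$. The additive errors and the times each sum to at most $CsM^{C_1+1}\le M^{-8}$. This proves \eqref{claim}, and also the bound $e\le4M$ used above. Finally $M'\le M^C$, so the cost is $M^{Cp}$, and \eqref{qchoice} holds for a $q$ which depends only on $\Om$.

\emph{Step 2.} Lemma \ref{rest}(ii), with parameter $M^8$, leads from $u$ to a state within $M^{-8}$ of some $\beta\in\cV$ with
\[
\|\beta-P\al\|\le\|u-P\al\|+2M^{-8},\qquad|\beta|_8\le M^C.
\]
By \eqref{flowbd} there is $C_0$, independent of Step 1, such that $\beta$, $\Phi^1_*\beta$, $\Phi^1_*\ph$ and $\Phi^1_*(\beta+\ph)$ have $C^4$ norms at most $M^{C_0}$.

Using \eqref{claim}, we come within $4M^{-7}$ of $P\Phi^1_*\beta$. The field $\Phi^1_*\ph$ is supported in $G$. So a kick with parameter $M^C\ge M^8$ brings us within $5M^{-7}$ of $P\Phi^1_*(\beta+\ph)$. Using \eqref{claim} with the sign $-$, we come within $11M^{-6}$ of $P(\beta+\ph)$. Since $11M^{-6}+2M^{-8}\le1/M$, we obtain \eqref{kick}. The total time is at most $4M^{-8}\le1/M$.
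\end{proof}

\subsection{A larger ball}
We fix $q$ as in Proposition \ref{conj}, and then $\kappa$ and $M_0$ as in Proposition \ref{twist}. All three depend only on $\Om$.

\begin{prop}\label{grow}
If $B(c,r)$ is $p$-accessible and $B(c,2(1+\kappa)r)\subset\Om$, then $G'=B(c,(1+\kappa)r)$ is $Cp$-accessible.
\end{prop}

\begin{proof}
Let $M,u,\al,\ph$ be as in Definition \ref{acc} for $G'$. Then $2+1/r\le2M$. Put $M'=C_2M^{20}$ with a large constant $C_2$, and $\varrho=\frac r8(M')^{-1/10}$.

By a partition of unity we write $\ph=\sum_{i=1}^L\ph_i$, where $\ph_i\in C_c^\infty(B(x_i,\varrho))$, $x_i\in\overline{G'}$, and
\[
L\le C(M')^{3/10},\qquad|\ph_i|_4\le CM^5(M')^{4/10}.
\]
If $|x_i-c|<r/2$, then $\ph_i$ is supported in $G$, and the kick $\ph_i$ is available. Otherwise apply Proposition \ref{twist} with $x_0=x_i$ and parameter $M'$. The time-one flow has Lipschitz constant at most $(M')^{1/10}$, so it maps $B(x_i,\varrho)$ into $B(c,7r/8)$. The kick $\ph_i$ is then provided by Proposition \ref{conj}.

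We perform these $L$ kicks in turn, with parameter $M'$ and references $\al+\sum_{l<i}\ph_l$. The $C^4$ norms of the references and the $L^2$ norms of the states are at most $CM^5(M')^{7/10}\le M'$. The errors and the times each sum to at most $L/M'\le1/M$. The cost is $(M')^{Cp}\le M^{Cp}$.
\end{proof}

\section{Proof of Theorems \ref{thm1} and \ref{thm2}}\label{sec5}

From now on $C$, $c$ and $m$ may depend on $\Om$ and $\om$, and may change from line to line. Both theorems rest on the following proposition, in which $\nu=1$.

\begin{prop}\label{global}
Let $0<\delta\le\frac12$ and $M\ge1/\delta$. Let $u\in\cH$ and $\al,\ph\in C^\infty(\overline\Om)$ satisfy $\|u\|,|\al|_4,|\ph|_4\le M$ and $\supp\ph\subset\{d\ge\delta\}$. Then $u$ can be steered in time $1/M$ at cost $M^{\delta^{-m}}$ to some $u'$ which satisfies \eqref{kick}.
\end{prop}

\begin{proof}
Put $B_x=B(x,d(x)/4)$, and fix $x_*\in\om$. By Lemma \ref{base} and finitely many applications of Proposition \ref{grow}, the ball $B_{x_*}$ is $C$-accessible.

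Suppose that $B_x$ is $p$-accessible and $|x'-x|\le d(x)/8$. Then $B(x',d(x)/8)\subset B_x$ is $p$-accessible. Since $d(x')\le9d(x)/8$, a bounded number of applications of Proposition \ref{grow} shows that $B_{x'}$ is $Cp$-accessible.

Any $x\in\Om$ is reached from $x_*$ in at most $C\log(2+1/d(x))$ such steps. Indeed, one moves first within a fixed connected compact subset of $\Om$, and then along a normal to $\pa\Om$. Hence $B_x$ is $(2+1/d(x))^m$-accessible.

Finally, split $\ph$ into at most $C\delta^{-n}$ pieces, with $C^4$ norms at most $CM\delta^{-4}$, supported in balls $B(x,\delta/4)$ with $d(x)\ge\delta$. Perform the corresponding kicks in turn, with a parameter $M^C$, and increase $m$.
\end{proof}

We shall also use the following approximation. For $v\in\cV$ and $0<\delta\le\frac12$, multiply $v$ by a cutoff which is $0$ on $\{d\le2\delta\}$ and $1$ on $\{d\ge3\delta\}$, and mollify at the scale $\delta$. By Hardy's inequality, the resulting field $a$ satisfies
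\begin{equation}\label{approx}
\supp a\subset\{d\ge\delta\},\qquad\|v-Pa\|\le C\delta\|\na v\|,\qquad|a|_4\le C\delta^{-6}\|v\|.
\end{equation}

To treat a general viscosity, note that $u$ solves \eqref{NS} on $(0,T)$ with force $f$ if and only if $\tilde u(t)=\nu^{-1}u(t/\nu)$ solves it on $(0,\nu T)$ with viscosity $1$ and force $\tilde f(t)=\nu^{-2}f(t/\nu)$. As $\nu\le1$, the $L^\infty$ and $L^2$ norms of $f$ are at most those of $\tilde f$.

\subsection{Approximate controllability}
Choose smooth fields $a_0,a_1$, supported in $\{d\ge\delta\}$ for some $\delta\le\frac12$, with $\|u_i-Pa_i\|\le\ep/4$. Put
\[
M_1=\max\Big\{\frac1\delta,\ \frac1{\ep\nu T},\ \|u_0\|,\ |a_0|_4,\ |a_1|_4\Big\},\qquad M=CM_1^2,
\]
with $C$ large. Let $\sigma=M^{-C}$ be the time of Lemma \ref{rest}. Then $1/M+\sigma\le\nu T$ and $3/M\le\ep/2$. We steer $\tilde u$ from $u_0/\nu$ in four stages.

First, apply Proposition \ref{global} with $\al=a_0/\nu$ and $\ph=-a_0/\nu$. The new state has norm at most $\ep/(4\nu)+1/M$. Second, let it evolve freely until the time $\nu T-\sigma$. Its norm does not exceed the same bound. Third, apply Proposition \ref{global} with $\al=0$, $\ph=a_1/\nu$ and parameter $1/\sigma$. Fourth, let the state evolve freely for the remaining time, which is at most $\sigma$. By Lemma \ref{rest}(i),
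\[
\|\tilde u(\nu T)-Pa_1/\nu\|\le\frac\ep{4\nu}+\frac3M .
\]
This gives \eqref{goal}, with
\begin{equation}\label{total}
\|f\|_{L^\infty}\le M_1^{C\delta^{-m}} .
\end{equation}
The choice of $a_0,a_1,\delta$ does not depend on $\nu$ or $T$, so \eqref{cost1} follows.

Now let $\|\na u_i\|\le R$. We take $a_i$ from \eqref{approx}, with $\delta=c\ep/R$. Then $M_1\le(2R/(\ep\nu T))^C$, and \eqref{total} gives \eqref{cost2} after increasing $m$.

If $u_0,u_1$ are supported in $K$, put $\delta=\frac12\min\{1,\operatorname{dist}(K,\pa\Om)\}$. We obtain $a_i$ by mollifying $u_i$ at the scale $\min\{\delta,c\ep/R\}$. The same bound for $M_1$ holds with a constant depending on $K$, and $\delta$ depends only on $K$. Theorem \ref{thm1} is proved. \qed

\subsection{Null controllability}
By the change of variables above it suffices to treat $\nu=1$. Indeed,
\[
\frac1{\nu T}+\log\Big(2+\frac{\|u_0\|}\nu\Big)\le2\Big(\frac1{\nu T}+\log(2+\|u_0\|)\Big),
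\]
and constants can be absorbed by increasing $m$. Put $\Lambda=1/T+\log(2+\|u_0\|)$.

\emph{Step 1. Small data.} This is a standard iteration; compare \cite{LTT}. For $\tau\le1$ let $\mathcal E=C([0,\tau];\cV)\cap L^2(0,\tau;H^2)$. Then $\|(z\cdot\na)z'\|_{L^2L^2}\le C\|z\|_{\mathcal E}\|z'\|_{\mathcal E}$, uniformly in $\tau$.

Let $z_0\in\cV$ and $y=\|\na z_0\|$. The Stokes solution $z$ of Proposition \ref{csl} satisfies $\|z\|_{\mathcal E}\le e^{C/\tau}y$ and $z(\tau)=0$. If $\|z\|_{\mathcal E}$ is small, the contraction principle gives a strong solution $u$ of the Navier--Stokes equations, with the same datum and control, such that $\|u-z\|_{\mathcal E}\le C\|z\|_{\mathcal E}^2$. So there is $C_3\ge1$ such that $e^{C_3/\tau}y\le1$ implies
\[
\|f\|_{L^2}+\|u\|_{\mathcal E}\le e^{C_3/\tau}y,\qquad\|\na u(\tau)\|\le e^{C_3/\tau}y^2 .
\]

Apply this on successive intervals of lengths $\tau_i=\frac T8(\frac34)^i$, $i\ge0$, whose sum is $T/2$. Let $y_i$ be the norm of the gradient at the start of the $i$th interval. If $y_i\le e^{-2C_3/\tau_i}$, then $y_{i+1}\le e^{-3C_3/\tau_i}\le e^{-2C_3/\tau_{i+1}}$. Hence every state with $\|\na u\|\le e^{-16C_3/T}$ is driven to $0$ in time $T/2$, by a control of $L^2$ norm at most $\sum_ie^{-C_3/\tau_i}\le C$.

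Put $\varrho=\frac12\sqrt T\,e^{-16C_3/T}$. By the energy inequality, a free solution which starts with $\|u\|\le\varrho$ meets this smallness condition within the time $T/4$. It remains to reach $\|u\|\le\varrho$ within the time $T/4$.

\emph{Step 2. Halving the norm.} Choose an integer $1\le L\le C\Lambda$ with $2^{-L}\|u_0\|\le\varrho$, and put $\theta=T/(8L)$. Suppose that the current state has norm $E\in(\varrho,\|u_0\|]$. Within the time $\theta$, a free solution reaches a state $v\in\cV$ with $\|v\|\le E$ and $\|\na v\|\le E/\sqrt\theta$. By \eqref{approx} with $\delta=c\sqrt\theta$, there is a field $a$, supported in $\{d\ge\delta\}$, with
\[
\|v-Pa\|\le E/4,\qquad|a|_4\le C\delta^{-6}\|u_0\|.
\]
We have $\delta^{-2}\le C\Lambda/T\le C\Lambda^2$. Hence $M=e^{C\Lambda}$ dominates $1/\theta$, $1/\delta$, $4/\varrho$, $\|u_0\|$ and $|a|_4$. Proposition \ref{global}, with $\al=a$ and $\ph=-a$, leads in time $\theta$ to a state of norm at most $E/4+\varrho/4\le E/2$.

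After at most $L$ repetitions the norm is at most $\varrho$. The time used is at most $2L\theta=T/4$, and the control is bounded by $M^{\delta^{-m}}\le\exp(C\Lambda^{m+1})$. We then apply Step 1, and leave the fluid at rest until the time $T$. Theorem \ref{thm2} is proved. \qed

\appendix

\section{Proof of Lemma \ref{cut}}\label{appA}

Let $v=P\al$. Schauder estimates for the Neumann problem give $|v|_{k+1}\le C|\al|_{k+2}$ for $k\le6$. The contraction $\iota_v(dx_1\wedge\dots\wedge dx_n)$ is a closed $(n-1)$-form. Its pull-back to $\pa\Om$ vanishes, because $v$ is tangent to the boundary.

Identify a collar $\{d<d_0\}$, $d_0\le1$, with $\pa\Om\times[0,d_0)$. Contract the form with the normal direction, and integrate along the normals from the boundary. By the homotopy formula, the result is a primitive of the form. In other words, there is a skew-symmetric matrix field $\Psi$ on the collar, depending linearly on $v$, with
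\[
\dv\Psi=v,\qquad|\Psi(x)|\le Cd(x)|v|_0,\qquad\|\Psi\|_{C^{k+1}}\le C|v|_{k+1}.
\]
Let $\chi$ be smooth, equal to $1$ near $0$, and supported in $[0,1)$. Define
\[
J_h\al=v-\dv\big(\chi(d/(d_0h))\Psi\big).
\]
This field is divergence-free and vanishes near $\pa\Om$. The subtracted term is supported in $\{d<h\}$ and is bounded by $C|v|_0$, which gives the $L^2$ estimate. The $C^k$ estimate follows from Leibniz's rule. \qed

\section{Proof of the lower bound \eqref{stokes}}\label{appB}

For the Stokes equations, a change of the time variable reduces the problem to $\nu=1$ and preserves the $L^1L^2$ norm of the force. By the assumption on $u_1-u_0$, there is a skew-symmetric $\Psi\in C_c^\infty(\Om\setminus\overline\om)$ such that
\[
\|\dv\Psi\|=1,\qquad 3\ep_0:=(u_1-u_0,\dv\Psi)_{L^2}>0 .
\]
Choose $\chi\in C_c^\infty(\Om\setminus\overline\om)$ equal to $1$ near $\supp\Psi$. Put $\psi(t)=\dv(\chi e^{(T-t)\Delta}\Psi)$, where $e^{t\Delta}$ is the heat semigroup of $\mathbb R^n$.

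The field $\psi$ is divergence-free and vanishes on $\om$. The Gaussian decay of the heat kernel gives $\|\psi_t+\Delta\psi\|\le Ce^{-2c/T}$. Moreover $\psi(0)\to\dv\Psi$ in $L^2$ as $T\to0$. Suppose that \eqref{goal} holds with $\ep\le\ep_0$, and that $T$ is small. Testing the Stokes equations with $\psi$, we find
\[
\ep_0\le(u(T),\psi(T))_{L^2}-(u_0,\psi(0))_{L^2}\le CTe^{-2c/T}\big(\|u_0\|+\|f\|_{L^1L^2}\big).
\]
This implies \eqref{stokes} for small $T$. \qed

\end{document}
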